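\documentclass{amsart}
\usepackage{amsmath,amssymb,esint,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\overline{s}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Line defects for arbitrary Frank constants]{Line defects in liquid crystals with variable degree of orientation and arbitrary Frank constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the one-constant approximation, Alper, Hardt and Lin described the defect set of minimizers of the modified Ericksen energy, and Alper showed that it is rectifiable. Both proofs depend on a monotonicity formula that is unavailable for unequal elastic constants. We prove a structure theorem for arbitrary Frank constants, provided that the elastic constant $\kappa$ of the degree of orientation is large. For every nontrivial minimizer, the non-orientable defects form a locally finite family of disjoint embedded H\"older curves, without endpoints or crossings. At every small scale $r$ these curves lie within $Cr/\sqrt{\kappa}$ of a line, and their dimension is at most $1+C/\kappa$. The remaining defects have dimension less than one. The proof replaces the frequency function by the balance of forces and torques.
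\end{abstract}

\maketitle

\section{Introduction}

\subsection{Defects and Monotonicity}
Ericksen \cite{Ericksen} proposed a theory of nematic liquid crystals in which the degree of orientation can vanish, so that line defects have finite energy. In the one-constant approximation, Lin \cite{Lin} identified its minimizers with harmonic maps into a cone and used Almgren's frequency function to bound the dimension of the defect set. Hardt and Lin \cite{HL} introduced the modified model, in which the director takes values in $\mathbf{RP}^2$. For this model, Alper, Hardt and Lin \cite{AHL} showed that the defect set is locally made of finitely many points and H\"older curves, which may cross at finitely many points. Alper \cite{Alper} then proved that the curves have finite length.

Much less is known for unequal elastic constants. Lin and Poon \cite{LP} proved existence and regularity of minimizers. Whether the dimension estimates survive is posed as an open problem in \cite[Section 1.2]{Alper}, where the lack of a monotone quantity is named as the obstacle. The same obstacle is present in the Oseen--Frank theory. There the singular set has dimension less than one \cite{HKL86,HKL88} and stays away from the boundary under strong anchoring \cite{DFWW}, but it is not known to be discrete. For anisotropic Landau--de Gennes energies, Contreras and Lamy \cite{CL} obtained small-energy estimates without monotonicity. These works do not describe line defects.

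In this article we describe the line defects for arbitrary Frank constants, when the elastic constant of the degree of orientation exceeds a threshold. The threshold does not depend on the domain, the potential or the boundary data. The conclusions concern the zero set of each minimizer, down to arbitrarily small scales.

\subsection{The Ericksen Model}
We realize the cone over $\mathbf{RP}^2$ as
$$\D=\left\{s\left(n\otimes n-\tfrac13 I\right): s\geq0,\ n\in\mathbf{S}^2\right\}.$$
Let $\Omega\subset\R^3$ be open and connected. A map $u\in H^1_{loc}(\Omega;\D)$ is written $u=(s,n)$, where $s$ is the degree of orientation and the director $n$ is defined up to sign on $\{s>0\}$. Its energy is $\int [X+\psi(s)]$, with
\begin{align*}
X&=s^2W+\kappa_5|\nabla s|^2+\kappa_6(\nabla s\cdot n)^2,\\
W&=\kappa_1(\dv n)^2+\kappa_2(n\cdot\curl n)^2+\kappa_3|n\times\curl n|^2\\
&\qquad+(\kappa_2+\kappa_4)\left[\tr(\nabla n)^2-(\dv n)^2\right],
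\end{align*}
and $X=0$ on $\{s=0\}$. We put $\kappa=\kappa_5\geq1$ and assume that
\begin{equation}\label{H}
\Lambda^{-1}|\nabla n|^2\leq W\leq\Lambda|\nabla n|^2,\qquad \Lambda^{-1}\leq1+\kappa_6/\kappa_5\leq\Lambda.
\end{equation}
Such a $\Lambda$ exists exactly when $X$ is positive definite, that is, when $\kappa_3>0$, $0<\kappa_2+\kappa_4<2\min\{\kappa_1,\kappa_2\}$ and $\kappa_5+\kappa_6>0$. In particular, all positive splay, twist and bend constants are allowed, and $\kappa_6$ may be comparable to $\kappa_5$.

We assume that $\psi\in C^1[0,\infty)$, $\psi(0)=0$ and $|\psi'(t)|\leq Mt$ for some $M>0$. This also covers Ericksen's potentials, which are $C^2$ on $[0,1)$ with $\psi'(0)=0$ and blow up at $1$, if the boundary values of $s$ are at most some $s_1\in(0,1)$. Indeed, let $s_2$ be the largest minimum point of $\psi$ on $[s_1,1)$. By truncation, a minimizer satisfies $s\leq s_2$, and it remains minimizing when $\psi$ is continued affinely beyond $s_2$.

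A \emph{minimizer} is a map that minimizes the energy under compactly supported changes. Minimizers are continuous, by Lemma \ref{Cont}. We split the defect set as
$$u^{-1}\{0\}=\Z_0\cup\Z_1.$$
Here $\Z_1$ is the set of \emph{non-orientable defects}: the points with no neighborhood $U$ such that $n$ has a continuous orientation on $U\cap\{s>0\}$. The set $\Z_0$ consists of the other zeros.

\subsection{The Main Result}
Set $R(x)=\min\{\dist(x,\partial\Omega),M^{-1/2}\}$, and let $B_\rho(E)$ denote the $\rho$-neighborhood of a set $E$. Our local result is the following.

\begin{theorem}\label{Local}
For every $\Lambda\geq1$ there are $\kappa_0$ and $C$, depending only on $\Lambda$, with the following property. Suppose that \eqref{H} holds, $\kappa\geq\kappa_0$, and $u\not\equiv0$ is a minimizer. Then for every $x\in\Z_1$ and $0<r\leq r_0R(x)$, where $r_0=r_0(\Lambda,\kappa)>0$, there is a line $L$ through $x$ such that
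\begin{equation}\label{Flat}
\Z_1\cap B_r(x)\subset B_{Cr/\sqrt\kappa}(L),\qquad L\cap B_r(x)\subset B_{Cr/\sqrt\kappa}(\Z_1).
\end{equation}
Moreover, for $0<\rho\leq r$, the set $\Z_1\cap B_r(x)$ can be covered by $C(r/\rho)^{1+C/\kappa}$ balls of radius $\rho$.
\end{theorem}

This leads to the main result.

\begin{theorem}\label{Main}
Under the hypotheses of Theorem \ref{Local}:
\begin{enumerate}[(i)]
\item $\Z_1$ is a relatively closed, embedded one-dimensional submanifold of $\Omega$ without boundary, with bi-H\"older local parametrizations. Thus it is a locally finite union of disjoint curves, which do not end, branch or cross in $\Omega$.
\item The Hausdorff dimension of $\Z_1$ is at most $1+C/\kappa$.
\item $\Hm^{d_0}(\Z_0)=0$ for some $d_0=d_0(\Lambda)<1$.
\end{enumerate}
\end{theorem}

This answers the question in \cite{Alper} only in part. We need $\kappa$ to be large, and $\kappa_0$ comes from a compactness argument. We do not prove that the curves have finite length or dimension exactly one. Nor do we prove that $\Z_0$ is discrete, which is the analogue of the open problem for the Oseen--Frank energy.

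\subsection{The Strategy of the Proof}
Put $\eps=\kappa^{-1/2}$. Where $s$ is close to $1$ on average, a line defect costs energy of order $1/\eps$ per unit length, whereas an orientable configuration costs energy of order $1$.

Section \ref{S2} collects the variational formulas. Section \ref{S3} constructs comparison maps, using the averaged projection of Hardt, Kinderlehrer and Lin \cite{HKL88} and a grid as in Luckhaus \cite{Luckhaus}. In Section \ref{S4} we show that on every small ball $s$ has relative mean oscillation $O(\eps)$ and the normalized energy is $O(1/\eps)$. These bounds replace the doubling estimates usually drawn from the frequency.

In Section \ref{S5} we let $\eps\to0$. Frame indifference makes the limit of the stress tensor symmetric. It is then the stress tensor of a stationary varifold, however anisotropic the energy is. Monotonicity is thus recovered in the limit, and a surgery shows that the limit is a single line. For isotropic energies, passing from the stress tensor to a stationary varifold goes back to Ambrosio and Soner \cite{AS}, whose blow-up argument we use, and to \cite{LR,BBO}. Concentration on segments, together with clearing-out lemmas like our Lemma \ref{Clear}, was established for isotropic energies by Canevari \cite{Canevari} and by Bulanyi, Van Schaftingen and Van Vaerenbergh \cite{BVV}.

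In Section \ref{S6} we return to fixed $\eps$. A line defect transmits a force of order $1/\eps$, while its surroundings exert forces and torques of order $1$. This gives \eqref{Flat}. As in \cite{AHL}, Reifenberg's theorem then provides the parametrization.

\section{Variational formulas and continuity}\label{S2}

Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $\Lambda$ and on their subscripts. We write $B_r=B_r(0)$ and
$$|Du|^2=\kappa|\nabla s|^2+s^2|\nabla n|^2,\qquad A=I+\frac{\kappa_6}{\kappa_5}\,n\otimes n,\qquad \sm(x,r)=\fint_{B_r(x)}s,$$
with $A=I$ on $\{s=0\}$. Then $\Lambda^{-1}|Du|^2\leq X\leq\Lambda|Du|^2$. If $u$ is a minimizer and $\lambda>0$, then $\lambda u(x+r\,\cdot)$ is a minimizer for the same elastic constants, with a potential whose constant is $Mr^2$.

The density is \emph{frame indifferent}: it is preserved when $u$ is replaced by $Ou(O^T(\cdot-b))O^T$, with $O\in SO(3)$ and $b\in\R^3$. We define the stress tensor $T$ by
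$$\frac{d}{dt}\Big|_{t=0}X\big(u,\nabla u\,(I+tH)\big)=X\tr H-T:H\qquad\text{for all }H\in\R^{3\times3}.$$
Since $X$ is quadratic in the gradient,
\begin{equation}\label{Trace}
\tr T=X,\qquad |T|\leq CX.
\end{equation}

\begin{lemma}
A minimizer satisfies
\begin{equation}\label{Outer}
\dv(A\nabla s^2)=\eps^2\big(2X+s\psi'(s)\big).
\end{equation}
For smooth, compactly supported $\xi$ and $\phi$, and skew matrices $K$,
\begin{equation}\label{Balance}
\int T:\nabla\xi=-\int\psi(s)\dv\xi,\qquad
\Big|\int\phi\,T:K\Big|\leq C|K|\int s^2|\nabla n||\nabla\phi|.
\end{equation}
If $r<R(x)$, then
\begin{equation}\label{Sup}
\sup_{B_{2r/3}(x)}s\leq C\,\sm(x,r),\qquad \int_{B_{r/2}(x)}X\leq C\kappa r\,\sm(x,r)^2.
\end{equation}
\end{lemma}

\begin{proof}
The variations $(1+t\phi)u$ and $u\circ(\mathrm{id}+t\xi)^{-1}$ give \eqref{Outer} and the first part of \eqref{Balance}. Next replace $n$ by $e^{t\phi K}n$. By frame indifference, the derivative of $X$ at $t=0$ is $-\phi\,T:K$, plus a term bounded by $C|K|s^2|\nabla n||\nabla\phi|$. This gives the second part.

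Replacing $s$ by $(s-t\phi)^+$, with $t,\phi\geq0$, does not increase $s^2W$. Hence $-\dv(A\nabla s)\leq\eps^2Ms$, and the local maximum principle gives the first estimate in \eqref{Sup}. The second follows by testing \eqref{Outer} with the square of a cutoff function.
\end{proof}

The next lemma is of the type proved in \cite{Lin,LP}. We include a proof for the target $\D$.

\begin{lemma}\label{Cont}
A minimizer is continuous, and $r^{-1}\int_{B_r(x)}X\to0$ as $r\to0$, for every $x\in\Omega$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $\kappa$. Let $B\Subset\Omega$ be a ball centered at $x$, and let $w_j\in H^1_0(B)$ solve $-\dv(A\nabla w_j)=\eps^2(2\min\{X,j\}+s\psi'(s))$. By \eqref{Outer}, $s^2+w_j$ is a subsolution, so $w_j\leq\sup_Bs^2$. The Green function of $A$ with pole $x$ is comparable to $|x-y|^{-1}$ near $x$, by \cite{LSW}. Hence $X(y)/|x-y|$ is integrable near $x$, which proves the second assertion.

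For a traceless symmetric matrix with eigenvalues $\lambda_1\geq\lambda_2\geq\lambda_3$ and leading unit eigenvector $n_1$, put $\Pi=(\lambda_1-\lambda_2)(n_1\otimes n_1-I/3)$. This defines a Lipschitz retraction onto $\D$, which is smooth where it is nonzero. Let $\bar u_r$ be the mean of $u$ on $B_r(x)$. Comparison with $\Pi(u+\phi(\bar u_r-u))$ for cutoffs $\phi$, and the usual hole-filling iteration, give
\begin{equation}\label{Cacc}
\int_{B_{r/2}(x)}|\nabla u|^2\leq \frac{C}{r^2}\int_{B_r(x)}|u-\bar u_r|^2+CMr^3\sup_{B_r(x)}s^2.
\end{equation}

Put $J(r)=r^{-1}\int_{B_r(x)}|\nabla u|^2+Mr^2$. We claim that, for some fixed $\theta$, we have $J(\theta r)\leq J(r)/2$ whenever $\frac12\leq|\bar u_r|\leq2$ and $J(r)$ is small enough. Consider minimizers $u_k$ on $B_1$ with $J_k=J_k(1)\to0$, whose means $\bar u_k$ tend to $p\neq0$. Then $p\in\D$, and a subsequence of $(u_k-\bar u_k)/\sqrt{J_k}$ converges weakly in $H^1$ to a map $v$ with values in $T_p\D$.

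Let $G$ generate a dilation or a rotation of $\D$. The variation $e^{t\phi G}u_k$ gives
$$\int\partial_{\nabla u}X(u_k,\nabla u_k)\cdot(Gu_k\otimes\nabla\phi)=O(J_k).$$
The vectors $Gp$ span $T_p\D$. Dividing by $\sqrt{J_k}$, we see that $v$ solves an elliptic system with constant coefficients. Its interior estimates, \eqref{Cacc} and \eqref{Sup} yield $\limsup J_k(\theta)/J_k\leq C\theta^2$. This proves the claim.

If $\limsup_{r\to0}|\bar u_r|>0$, then after multiplying $u$ by a constant we can iterate the claim at all points near $x$. By Morrey's lemma, $u$ is continuous near $x$. Otherwise $\sm(x,r)\to0$ by the Poincar\'e inequality, and $\sup_{B_r(x)}s\to0$ by \eqref{Sup}.
\end{proof}

\section{Comparison maps}\label{S3}

For $|a|\leq\frac12$, $|v|\leq1$ and $v\neq a$, let $\pi_a(v)$ be the point where the ray from $a$ through $v$ meets $\mathbf{S}^2$. Then $\pi_a$ is the identity on $\mathbf{S}^2$, and $\pi_{-a}(-v)=-\pi_a(v)$. The derivatives of $\pi_a(v)$ in $a$ and $v$ are bounded by $C/|v-a|$.

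We call $u=(s,n)$ and a Lipschitz line field $m$ \emph{compatible} on $U$ if they have local representatives $sn\in H^1$ and $m$, with values in $\R^3$ and $\mathbf{S}^2$, that change by a common locally constant sign on overlaps.

\begin{lemma}\label{Interp}
Let $u\in H^1(U;\D)$ and $m$ be compatible on a bounded open set $U$, and let $\chi:U\to[0,1]$ be Lipschitz. There is a map $(s,n')\in H^1(U;\D)$ with $n'=n$ on $\{\chi=0\}$, $n'=m$ on $\{\chi=1\}$, and
$$\int_Us^2|\nabla n'|^2\leq C\int_Us^2\big(|\nabla n|^2+|\nabla m|^2+|\nabla\chi|^2\big).$$
\end{lemma}

\begin{proof}
Put $v=(1-\chi)n+\chi m$ and $n'=\pi_{Hm}(v)$, where $H\in\R^{3\times3}$ and $|H|\leq\frac12$. A common change of sign leaves the line field $n'$ unchanged. If $H$ is uniformly distributed, then $Hm$ has a bounded density in $\R^3$, so the mean of $|v-Hm|^{-2}$ is bounded at each point. Fubini's theorem gives an $H$ for which the estimate holds. To see that $sn'\in H^1$, multiply it by $\min\{1,j|v-Hm|\}$. The products satisfy the same gradient bound, uniformly as $j\to\infty$.
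\end{proof}

\begin{lemma}\label{Square}
Let $Q$ be the unit square, and let $\gamma=(s,n)\in H^1(\partial Q;\D)$ satisfy $s\leq S$.
\begin{enumerate}[(a)]
\item There is an extension $w$ to $Q$, with degree of orientation at most $S$, such that
$$\int_Q|Dw|^2\leq C\int_{\partial Q}|D\gamma|^2+CS^2/\eps.$$
\item If $\frac12\leq s\leq\frac32$ and $n$ is orientable along $\partial Q$, the last term can be omitted.
\item If $s\geq\frac12$ and $n$ is not orientable along $\partial Q$, every continuous $H^1$ extension $w$ satisfies $\int_Q|Dw|^2\geq c/\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may replace $Q$ by the unit disc, with polar coordinates $(\rho,\vartheta)$.

(a) Orient $n$ on each component of $\{s>0\}\subset[0,2\pi]$. This gives an $H^1$ path $sn$ whose end values differ by a factor $(-1)^j$, with $j\in\{0,1\}$. The radially constant extension of $\gamma$ to $\{\frac12<\rho<1\}$ is then compatible with $m=(\cos\frac{j\vartheta}2,\sin\frac{j\vartheta}2,0)$. On this annulus use Lemma \ref{Interp} to pass from $n$ to $m$, and keep the director $m$ further inside. On $\{\frac14<\rho<\frac12\}$ interpolate linearly between $s$ and its mean $\sm$. On $\{\rho<\frac14\}$ take the degree of orientation $\sm\,(4\rho)^\eps$, which costs at most $CS^2/\eps$.

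(b) Extend $s$ and an orientation of $n$ harmonically. Apply $\pi_a$ to the latter extension, and average over $|a|\leq\frac12$.

(c) By mollifying and applying $\Pi$, we may assume that $w=(s,n)$ is smooth where $s>\frac15$, and that $s>\frac13$ on the boundary. For almost every $t\in(\frac14,\frac13)$, the set $\{s=t\}$ is a finite union of closed curves, homologous to the boundary in $\{s\geq t\}$. Along one of them $n$ is not orientable, so $\int_{\{s=t\}}|\nabla n|\geq\pi$. Since $|Dw|^2\geq2\eps^{-1}s|\nabla s||\nabla n|$, the coarea formula proves the claim.
\end{proof}

\begin{lemma}\label{Layer}
Let $0<\eta<10^{-2}$, and let $u=(s,n)\in H^1(B_1;\D)$ satisfy $s\leq S$.
\begin{enumerate}[(a)]
\item Let $v\in H^1(B_1;\D)$ have degree of orientation $s_v\leq S$. There are cubes $P'$, $P$ with $B_{1/4}\subset P'\subset P\subset B_{9/10}$, and a map $w\in H^1(B_1;\D)$ with $s_w\leq S$, such that $w=v$ in $P'$, $w=u$ outside $P$, and
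$$\int_{P\setminus P'}|Dw|^2\leq C\eta\int_{B_1}\big(|Du|^2+|Dv|^2\big)+C_\eta\kappa\Big(\int_{B_1\setminus B_{1/4}}|s-s_v|\Big)^2+\frac{C_\eta S^2}{\eps}.$$
\item There is $\delta_\eta>0$ with the following property. Suppose that $u$ is continuous, $\sm(0,1)=1$ and $\int_{B_1}|Du|^2\leq\delta_\eta/\eps$. Then (a) holds for a suitable constant map $v$ with $s_v=1$, with the last term replaced by $C_\eta\min\{1,\int_{B_1}s|\nabla n|\}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $f=|Du|^2+|Dv|^2$. By Fubini's theorem we can translate a cubical grid of side $\eta$ so that $u$ and $v$ are $H^1$ on its faces and edges in $B_1$, with matching traces, and
\begin{gather*}
\eta\sum_{\text{faces}}\int f+\eta^2\sum_{\text{edges}}\int f\leq C\int_{B_1}f,\qquad
\eta^2\sum_{\text{edges}}\int s|\nabla n|\leq C\int_{B_1}s|\nabla n|,\\
\eta^3\sum_{\text{vertices outside }B_{1/4}}|s-s_v|\leq C\int_{B_1\setminus B_{1/4}}|s-s_v|.
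\end{gather*}
There are at least $c/\eta$ concentric layers $P\setminus P'$, one cell thick, with $B_{1/4}\subset P'\subset P\subset B_{9/10}$. Choose one whose faces and edges contribute at most $C\eta\int_{B_1}f$ to the first inequality.

Set $w=u$ on $\partial P$ and $w=v$ on $\partial P'$. Each remaining edge $E$ of the layer joins a vertex $p\in\partial P$ to $\partial P'$. On $E$, interpolate the degree of orientation linearly and the director along a shortest geodesic. Then
$$\eta\int_E|Dw|^2\leq2\kappa|s-s_v|^2(p)+2\eta\int_Ef+CS^2.$$
Fill each remaining face $F$ by Lemma \ref{Square}(a), at cost $C\eta\int_{\partial F}|Dw|^2+CS^2/\eps$. Finally, extend $w$ to each cell so that it is homogeneous of degree zero about the center. This costs at most $C\eta$ times the energy on the boundary of the cell. Summation proves (a).

(b) Choose the grid and the layer as above, with $s_v=1$ and $Dv=0$. Since $\int_{B_1}|\nabla s|^2\leq\delta_\eta$, we have $|s-1|\leq\frac12$ on the edges of $\partial P$ if $\delta_\eta$ is small. By Lemma \ref{Square}(c), after decreasing $\delta_\eta$, the director is orientable around each face of $\partial P$. As $\partial P$ is simply connected, we can orient $n$ on the union of its edges.

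Let $v=(1,n(p_0))$ for a vertex $p_0\in\partial P$. On the edges $E$, use shortest geodesics of $\mathbf{S}^2$ from $n(p)$ to $n(p_0)$. Their lengths are at most $C_\eta\min\{1,\int_{B_1}s|\nabla n|\}$. All remaining faces can now be filled by Lemma \ref{Square}(b).
\end{proof}

We will use the following absorption lemma, cf. \cite[Section 2.8]{Simon}.

\begin{lemma}\label{Absorb}
There is an absolute $\eta_0>0$ with the following property. If a finite measure $\nu$ on $B_1$ satisfies $\nu(B_{\rho/4}(y))\leq\eta_0\nu(B_\rho(y))+G\rho^{-5}$ for all $B_\rho(y)\subset B_1$, then $\nu(B_{1/4})\leq CG$.
\end{lemma}

\begin{proof}
Let $Y$ be the supremum of $\rho^5\nu(B_{\rho/4}(y))$ over these balls. Cover $B_{\rho/4}(y)$ by boundedly many balls of radius $\rho/64$ centered in it, and apply the hypothesis to each. This gives $Y\leq C\eta_0Y+CG$.
\end{proof}

\section{Energy estimates}\label{S4}

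From now on $\eps$ is small, depending on $\Lambda$, and $u\not\equiv0$. We use the scale-invariant quantities
$$\omega(x,r)=\fint_{B_r(x)}\Big|\frac{s}{\sm(x,r)}-1\Big|,\qquad e(x,r)=\frac1{r\,\sm(x,r)^2}\int_{B_r(x)}X.$$
Along sequences of minimizers the elastic constants and potentials may vary, but $\Lambda$ is fixed.

\begin{lemma}\label{Harmonic}
Let $u_k$ be minimizers with $M\leq1$ and $\eps_k\to0$. Suppose that on each compact subset of an open set $U$ they are defined and uniformly bounded for large $k$. Then a subsequence of $s_k$ converges in $L^2_{loc}(U)$ to a harmonic function.
\end{lemma}

\begin{proof}
By \eqref{Sup}, $\eps_k^2X_k$ is locally bounded in $L^1$. We may assume that $s_k\rightharpoonup h$ in $H^1_{loc}$ and that $\kappa_6/\kappa_5\to b$. Put $a=\min\{1,1+b\}$. Take a small ball compactly contained in $U$, and rescale it to $B_1$. Let $g$ be obtained from $h$ by harmonic replacement in $B_{1/4}$.

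The minimum of $|z|^2+b(m\cdot z)^2$ over unit vectors $m$ is $a|z|^2$. Smooth unit vector fields are dense in measure among measurable ones. Hence, given $\eta$, there is a smooth $m:\overline{B_1}\to\mathbf{S}^2$ with
$$\int_{B_1}\big[|\nabla g|^2+b(m\cdot\nabla g)^2-a|\nabla g|^2\big]\leq\eta,$$
and the integrand is nonnegative. Apply Lemma \ref{Layer}(a) to $u_k$ and $v=(g,m)$, use minimality, and multiply by $\eps_k^2$. We obtain cubes $P_k\supset B_{1/4}$ with
$$a\int_{P_k}|\nabla s_k|^2\leq a\int_{P_k}|\nabla g|^2+O(\eta)+o(1).$$
Pass to a subsequence along which $P_k$ converges, and then let $\eta\to0$. Since $g=h$ outside $B_{1/4}$, lower semicontinuity gives $\int_{B_{1/4}}|\nabla h|^2\leq\int_{B_{1/4}}|\nabla g|^2$. Therefore $h=g$.
\end{proof}

No doubling condition is assumed in the next lemma.

\begin{lemma}\label{Harnack}
Let $\sigma>0$, and let $\eps$ be small depending on $\sigma$ and $\Lambda$. If $r<R(x)$ and $u\not\equiv0$ in $B_r(x)$, then there is a positive harmonic function $h$ on $B_r(x)$ with
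$$\fint_{B_{3r/4}(x)}|s-h|\leq\sigma h(x).$$
\end{lemma}

\begin{proof}
Suppose that $u_k$ are counterexamples on $B_1$, with $\eps_k\to0$. Normalize them so that $(1-|x|)^3s_k(x)$ has maximum $1$, attained at $x_k$. Put $d_k=1-|x_k|$.

Suppose that $d_k\to0$ along a subsequence, and apply Lemma \ref{Harmonic} to $d_k^3u_k(x_k+d_ky)$. After a rotation we obtain a harmonic function $h$ on $\{y_3>-1\}$ with $0\leq h\leq(1+y_3)^{-3}$. It is nonzero by \eqref{Sup}, hence positive. But Harnack's inequality in $B_{t+1}(te_3)$ gives $h(0)\leq Ct^2h(te_3)\leq C/t$ for all $t\geq1$. This is a contradiction.

Thus $d_k$ stays away from $0$. By Lemma \ref{Harmonic} and \eqref{Sup}, a subsequence of $s_k$ converges to a positive harmonic function on $B_1$. So $u_k$ is not a counterexample for large $k$.
\end{proof}

In particular, if $u$ vanishes on $B_{r/2}(x)$ and $r<R(x)$, then it vanishes on $B_r(x)$. Since $\Omega$ is connected, $u$ vanishes on no ball, and $\omega$ and $e$ are well defined.

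\begin{definition}
A minimizer is \emph{tame} in an open set $U\Subset\Omega$ if every ball $B_r(x)\subset U$ satisfies
$$Mr^2\leq1,\qquad\sup_{B_r(x)}s\leq C_0\,\sm(x,r),\qquad\omega(x,r)\leq C_0\eps,\qquad e(x,r)\leq C_0/\eps.$$
The constant $C_0=C_0(\Lambda)$ is fixed by the next lemma.
\end{definition}

\begin{lemma}\label{Tame}
There are $C_0(\Lambda)$ and $r_1(\Lambda,\kappa)>0$ such that $u$ is tame in $B_{r_1R(x)}(x)$ for every $x\in\Omega$.
\end{lemma}

\begin{proof}
Let $r\leq R(x)/4$. Lemma \ref{Harnack} and \eqref{Sup} give $\sup_{B_r(x)}s\leq C\sm(x,r)$. Rescale so that $x=0$, $r=1$ and $\sm(0,1)=1$, and write $\omega=\omega(0,1)$. In each ball $B_\rho(y)\subset B_1$, apply Lemma \ref{Layer}(a) with a constant map $v$ such that $s_v=1$. Minimality gives
$$\int_{B_{\rho/4}(y)}X\leq C\eta\int_{B_\rho(y)}X+C_\eta\rho^{-5}(\kappa\omega^2+1/\eps).$$
Fix $\eta$ small. By Lemma \ref{Absorb},
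\begin{equation}\label{Energy}
\int_{B_{1/4}}X\leq C(\kappa\omega^2+1/\eps).
\end{equation}

Let $g$ solve $\dv(A\nabla g)=0$ in $B_{1/4}$, with boundary values $s^2$. The Green operator is bounded on $L^\infty$, hence on $L^1$. Thus \eqref{Outer} and \eqref{Energy} imply
$$\|s^2-g\|_{L^1}\leq C(\omega^2+\eps),\qquad\|g-1\|_{L^1}\leq C(\omega+\eps).$$
By the De Giorgi--Nash theorem, $\|g-1\|_{C^\alpha(B_{1/8})}\leq C(\omega+\eps)$ for some $\alpha=\alpha(\Lambda)>0$. Let $\theta\leq\frac18$ and suppose that $\omega+\eps\leq c\theta^3$. Then $g(0)\geq\frac12$ and $\sm(0,\theta)\geq\frac12$. Since $|s-\sqrt{g(0)}|\leq2|s^2-g(0)|$, we find
$$\omega(0,\theta)\leq C\theta^\alpha\omega+C\theta^{-3}(\omega^2+\eps).$$
We can therefore fix $\theta$, and then $\omega_0$, so that
$$\omega(x,r)\leq\omega_0\quad\Longrightarrow\quad\omega(x,\theta r)\leq\tfrac12\omega(x,r)+C\eps.$$

Lemma \ref{Harnack} gives $\omega(x,\lambda R(x))\leq C\lambda+C\sigma\lambda^{-3}\leq\omega_0$, if we choose first $\lambda$ and then $\sigma$ small. Iterating, we get $\omega(x,\theta^j\lambda R(x))\leq2^{-j}+C\eps$. The same bound, up to a factor $C$, holds at the intermediate radii. Hence $\omega(x,r)\leq C\eps$ once $r/R(x)$ is small depending on $\Lambda$ and $\eps$. Then \eqref{Energy}, applied at radius $4r$, gives $e(x,r)\leq C/\eps$. The lemma follows because $R$ is $1$-Lipschitz.
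\end{proof}

If $u$ is tame in $B_r(x)\supset B_\rho(y)$, then
\begin{equation}\label{Means}
\Big|\frac{\sm(y,\rho)}{\sm(x,r)}-1\Big|\leq C_0\eps\Big(\frac r\rho\Big)^3,\qquad
\sm(x,\rho)\geq c\Big(\frac\rho r\Big)^{C\eps}\sm(x,r).
\end{equation}
The second inequality follows by iterating the first.

\begin{lemma}\label{Clear}
There are $\delta>0$ and $d_0<1$, depending only on $\Lambda$, with the following property. If $u$ is tame in $B_r(x)$ and $e(x,r)\leq\delta/\eps$, then $e(y,\rho)\leq C$ for all $B_\rho(y)\subset B_{r/8}(x)$, and
$$\Hm^{d_0}\big(u^{-1}\{0\}\cap B_{r/8}(x)\big)=0.$$
\end{lemma}

\begin{proof}
Take $x=0$ and $r=1$. Suppose that $B_\rho(y)\subset B_1$ and $\Lambda e(y,\rho)\leq\delta_\eta/\eps$, and write $\sm=\sm(y,\rho)$. Apply Lemma \ref{Layer}(b). The oscillation of $s$ can be bounded either by tameness or by the Poincar\'e inequality, so
\begin{equation}\label{Reverse}
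\fint_{B_{\rho/4}(y)}X\leq C\eta\fint_{B_\rho(y)}X+C_\eta\min\Big\{\frac{\sm}{\rho},\fint_{B_\rho(y)}X^{1/2}\Big\}^2+CM\sm^2.
\end{equation}
Fix $\eta=\eta(\Lambda)$ small enough for the three uses of this inequality below.

First, \eqref{Reverse} gives $e(y,\rho/4)\leq\frac12e(y,\rho)+C$. For $y\in B_{1/2}$ we have $e(y,\frac12)\leq C\delta/\eps$. If $\delta$ and $\eps$ are small, induction gives $e(y,\rho)\leq C\delta/\eps+C$ for all $\rho\leq\frac12$. Thus \eqref{Reverse} holds on every ball contained in $B_{1/2}$.

Second, let $B_\rho(y)\subset B_{1/8}$. Then $B_{4\rho}(y)\subset B_{1/2}$, and $s\leq C\sm(y,\rho)$ on $B_{4\rho}(y)$. Lemma \ref{Absorb}, applied in this ball, gives $e(y,\rho)\leq C$.

Third, \eqref{Reverse} is a reverse H\"older inequality with a small absorbable term. By Gehring's lemma in the form \cite[Chapter V, Proposition 1.1]{Giaquinta}, $\nabla s\in L^p_{loc}(B_{1/2})$ for some $p=p(\Lambda)\in(2,3)$. Put $d_0=2-p/2$. For $\Hm^{d_0}$-almost every $y\in B_{1/8}$ we have $\int_{B_\rho(y)}|\nabla s|^p=o(\rho^{d_0})$. At such a point, the Poincar\'e inequality on dyadic balls gives $|\sm(y,\rho)-s(y)|=O(\rho^{1/2-1/p})$. If $s(y)=0$, this contradicts \eqref{Means} as soon as $C\eps<\frac12-\frac1p$.
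\end{proof}

\begin{definition}
Let $\Gamma$ be the set of $x\in\Omega$ such that $e(x,r)>\delta/\eps$ whenever $u$ is tame in $B_r(x)$.
\end{definition}

By Lemma \ref{Cont}, $\Gamma\subset u^{-1}\{0\}$. By Lemma \ref{Clear}, $\Gamma$ is relatively closed and
\begin{equation}\label{Residual}
\Hm^{d_0}\big(u^{-1}\{0\}\setminus\Gamma\big)=0.
\end{equation}

Almost every translate of a polyhedral arc or disc misses a given $\Hm^1$-null set. Hence $B\cap\{s>0\}$ is connected and simply connected for each ball $B\Subset\Omega\setminus\Gamma$. On this set $n$ has exactly two continuous orientations. For each of them, $sn$ extends by zero to a continuous $H^1$ vector field on $B$. These local orientations define a double cover of $\Omega\setminus\Gamma$.

We call a loop in $\Omega\setminus\Gamma$ \emph{odd} if it does not lift to a closed loop in this cover. A disc in $\Omega$ whose boundary is odd must meet $\Gamma$.

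\section{Topological structure}\label{S5}

\begin{definition}
A sequence of minimizers $u_k$ is \emph{admissible, with limit $\mu$}, if $\eps_k\to0$, each $u_k$ is tame in $B_{R_k}$ with $R_k\to\infty$, $\sm_k(0,1)=1$, and $\eps_kX_k\,dx\rightharpoonup\mu$ as Radon measures on $\R^3$. We write $\Sigma=\operatorname{spt}\mu$.
\end{definition}

By \eqref{Means}, the mean of $s_k$ on any fixed ball is $1+O(\eps_k)$. The last condition in the definition can therefore always be achieved by passing to a subsequence. Tameness and Lemma \ref{Clear} give
\begin{equation}\label{Ahlfors}
cr\leq\mu(B_r(x))\leq Cr\qquad\text{for }x\in\Sigma,\ r>0.
\end{equation}
Together with the Poincar\'e inequality, they also show that for each compact $E$ disjoint from $\Sigma$ and all large $k$,
\begin{equation}\label{Away}
E\cap\Gamma_k=\emptyset,\qquad\int_E\big[X_k+\eps_k^{-2}(s_k-1)^2\big]=O(1).
\end{equation}

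\begin{lemma}\label{Varifold}
The ratio $\mu(B_r)/r$ is nondecreasing. If it is a positive constant, then
\begin{equation}\label{Cone}
\mu=\sum_{i=1}^N\theta_i\,\Hm^1\llcorner\{ta_i:t\geq0\}
\end{equation}
for finitely many distinct $a_i\in\mathbf{S}^2$ and some $\theta_i>0$.
\end{lemma}

\begin{proof}
By \eqref{Trace}, a subsequence of $\eps_kT_k\,dx$ converges to $\tau\mu$, where $\tau$ is a bounded matrix field of trace $1$. On bounded sets, $\eps_k\int s_k^2|\nabla n_k|=O(\eps_k^{1/2})$. Thus \eqref{Balance} shows that $\tau$ is symmetric and that $\int\tau:\nabla\xi\,d\mu=0$ for all test fields $\xi$.

Let $x\in\Sigma$ be a $\mu$-Lebesgue point of $\tau$. By \eqref{Ahlfors}, the measures $r^{-1}\mu(x+r\,\cdot)$ subconverge, as $r\to0$, to a nonzero measure $\nu$ with $\nu(B_t)\leq Ct$ for all $t$. It satisfies $\int\tau(x):\nabla\xi\,d\nu=0$, so it is invariant under translations in the range of $\tau(x)$. The growth bound forces this range to have dimension at most one. Hence $\tau=v\otimes v$ for a unit vector field $v$.

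Testing with radial fields now gives the usual monotonicity formula
$$\frac{\mu(B_r)}r-\frac{\mu(B_\rho)}\rho=\int_{B_r\setminus B_\rho}\frac{|x|^2-(v\cdot x)^2}{|x|^3}\,d\mu.$$
If the ratio is constant, then $v$ is radial. The fields $\xi=f(x/|x|)g(|x|)x/|x|$ then give $\int fg'\,d\mu=0$. So in polar coordinates $\mu$ is the product of $dr$ and a finite measure on $\mathbf{S}^2$. By \eqref{Ahlfors}, every point in the support of the latter is an atom of mass at least $c$.
\end{proof}

Suppose that $\mu$ has the form \eqref{Cone}. By \eqref{Away} we may pass to a subsequence along which the parity of a small circle around $a_i$ in $\mathbf{S}^2$ is independent of $k$. We call the ray odd or even accordingly. These circles together bound a surface that misses $\Gamma_k$, so the number of odd rays is even.

Join the corresponding points $a_i$ in pairs by chords $I_1,\dots,I_q$ of least total length, where $q=0$ is allowed. The chords are disjoint, since two crossing chords could be exchanged for shorter ones.

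\begin{lemma}\label{Surgery}
Let $u_k$ and $u_k'$ be admissible sequences that have the same elastic constants for each $k$. Suppose that their limits $\mu$ and $\mu'$ have the form \eqref{Cone}, and that $\mu'$ has an odd ray of density $\theta'$. Then the densities and chords of $\mu$ satisfy
$$\sum_{i=1}^N\theta_i\leq\theta'\sum_{j=1}^q|I_j|.$$
\end{lemma}

\begin{proof}
The chords, together with the parts of the odd rays outside $B_1$, form a union $\Gamma^*$ of disjoint polygonal lines. Orient them. Linking number with $\Gamma^*$ is a class in $H^1(\R^3\setminus\Gamma^*;\mathbf{Z})$. Represent it by a smooth map
$$m:\R^3\setminus\Gamma^*\to\mathbf{RP}^1\subset\mathbf{RP}^2.$$
This line field is non-orientable along exactly those loops that have odd linking number.

Fix a small $\rho>0$, and let $V=B_3\setminus\bigcup_i\overline{B_\rho(a_i)}$. The compact sets
$$E_0=\overline V\cap\big((\Sigma\setminus B_1)\cup\{|x|\geq2\}\big),\qquad E_j=\overline V\cap I_j\quad(1\leq j\leq q)$$
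are disjoint. Put $u_k^0=u_k$. For $j\geq1$, choose a rigid motion that carries a segment of the given odd ray of $\mu'$, far from its vertex, onto $I_j$. Let $u_k^j$ be the image of $u_k'$ under this motion, acting on both the domain and the director. By frame indifference, its limit measure near $I_j$ is $\theta'$ times length on the line containing $I_j$.

Write $t_j=\dist(\cdot,E_j)$. Choose $\sigma>0$ so small that the sets $\{t_j\leq3\sigma\}$ are disjoint and $\{t_0\leq3\sigma\}$ misses $\overline{B_1}$. We also require that, for $j\geq1$, the limit measure of $u^j_k$ in $\{t_j\leq3\sigma\}$ is carried by the line containing $I_j$. Then $\overline V\cap\{\sigma\leq t_j\leq3\sigma\}$ misses both $\Gamma^*$ and the support of the limit measure of $u_k^j$.

On this set, $u_k^j$ and $m$ are compatible for large $k$. Indeed, for $j\geq1$ the set lies in a hollow cylinder around $I_j$. For $j=0$ it lies in $\overline{B_3}\setminus B_1$ with thin cones around the rays removed. In either region the first homology is generated by meridians, and on each meridian the two line fields have the same parity. Their orientation covers are therefore isomorphic.

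Define $w_k$ on $V$ as follows.
\begin{itemize}
\item On $\{t_j\leq\sigma\}$, let $w_k=u_k^j$.
\item On $\{\sigma<t_j<2\sigma\}$, change the director of $u^j_k$ to $m$ by Lemma \ref{Interp}.
\item On $\{2\sigma\leq t_j\leq3\sigma\}$, keep the director $m$ and interpolate linearly from $s_k^j$ to $1$.
\item Elsewhere, let $w_k=(1,m)$.
\end{itemize}
By \eqref{Away}, the energy of $w_k$ in the last three regions is bounded independently of $k$. Also $w_k=u_k$ on $B_3\setminus B_2$.

For large $k$, the energy of $w_k$ in $B_{2\rho}(a_i)\setminus B_\rho(a_i)$ is at most $C\rho/\eps_k$. Choose a concentric sphere in this shell on which the energy is at most $C/\eps_k$. Inside it, define $w_k$ by homogeneous extension of degree zero, at cost $C\rho/\eps_k$. Now $w_k$ is a competitor for $u_k$ in $B_3$, and the potential energies are bounded. Minimality gives
$$\mu(B_3)\leq\mu(B_3\setminus B_1)+\theta'\sum_j|I_j|+CN\rho.$$
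Let $\rho\to0$.
\end{proof}

\begin{lemma}\label{Line}
If the limit of an admissible sequence is nonzero, then it is a constant multiple of length on a line $L$. Along a subsequence, each fixed circle around $L$ is odd for large $k$.
\end{lemma}

\begin{proof}
Suppose first that $\mu$ has the form \eqref{Cone}. If $q=0$, the construction in Lemma \ref{Surgery} needs no second sequence, and it gives $\mu(B_1)=0$. So $q\geq1$. Apply that lemma with $u_k'=u_k$, taking for $\theta'$ the least density of an odd ray. Then
$$2q\theta'\leq\sum_i\theta_i\leq\theta'\sum_j|I_j|\leq2q\theta'.$$
Hence there are no even rays, all densities agree, and all chords are diameters. The chords are disjoint, so $q=1$. This proves the lemma for cones.

In general, translate and renormalize so that $0\in\Sigma$. Let $\mu_0$ and $\mu_\infty$ be subsequential limits of $\lambda^{-1}\mu(\lambda\,\cdot)$ as $\lambda\to0$ and as $\lambda\to\infty$. By a diagonal argument, each is the limit of an admissible sequence $u_k(\lambda_k\,\cdot)/\sm_k(0,\lambda_k)$, with $\lambda_k$ varying slowly enough. The two sequences have the same elastic constants.

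By monotonicity, $\mu_0$ and $\mu_\infty$ have constant density ratios, say $2\theta_0$ and $2\theta_\infty$, and
$$2\theta_0\leq\mu(B_r)/r\leq2\theta_\infty\qquad\text{for all }r>0.$$
By Lemma \ref{Varifold} and the first paragraph, both measures are carried by odd lines. Lemma \ref{Surgery}, with $\mu_\infty$ and $\mu_0$ in the roles of $\mu$ and $\mu'$, gives $\theta_\infty\leq\theta_0$. Thus $\mu(B_r)/r$ is constant, and the first paragraph applies to $\mu$ itself.
\end{proof}

\begin{corollary}\label{Rough}
\begin{enumerate}[(a)]
\item For every $\sigma\in(0,10^{-2})$ there is $K_\sigma\geq20$ such that the following holds when $\eps$ is small depending on $\sigma$ and $\Lambda$. If $x\in\Gamma$ and $u$ is tame in $B_{K_\sigma r}(x)$, then there is a line $L$ through $x$ with
$$\Gamma\cap B_{20r}(x)\subset B_{\sigma r}(L).$$
Moreover, every circle of radius $r$ with axis $L$ and center in $B_{10r}(x)$ is odd.
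\item There is $K_*=K_*(\Lambda)$ such that the following holds for small $\eps$. If $u$ is tame in $B_{K_*r}(x)$ and $\Gamma\cap B_{2r}(x)=\emptyset$, then $e(x,r)\leq C$.
\end{enumerate}
\end{corollary}

\begin{proof}
If either assertion fails, rescaling gives an admissible sequence of counterexamples with $x=0$ and $r=1$. In (a), \eqref{Away} gives $0\in\Sigma$. Then Lemma \ref{Line} and \eqref{Away} give the conclusion for large $k$.

In (b) we may assume that $e_k(0,1)\to\infty$. By \eqref{Away}, $\Sigma$ meets $\overline{B_1}$. By Lemma \ref{Line}, some disc in $B_2$ has odd boundary for large $k$. This disc meets $\Gamma_k$, a contradiction.
\end{proof}

\section{Flatness bound}\label{S6}

For $x\in\Gamma$, define
$$\beta(x,r)=\frac1r\,\min_{L\ni x}\ \sup_{y\in\Gamma\cap B_r(x)}\dist(y,L),$$
where $L$ ranges over lines. The quadratic dependence in the next lemma is due to Mattila and Vuorinen \cite{MV}.

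\begin{lemma}\label{Cover}
Suppose that $\beta(y,t)\leq b\leq10^{-2}$ for all $y\in\Gamma\cap B_r(x)$ and $t\leq4r$. Then for $\rho\leq r$, the set $\Gamma\cap B_r(x)$ can be covered by $C(r/\rho)^{1+100b^2}$ balls of radius $\rho$.
\end{lemma}

\begin{proof}
A subset of diameter at most $D\leq2r$ lies within $2bD$ of a line. Bisecting its projection to that line splits it into two sets of diameter at most $\frac D2\sqrt{1+64b^2}$. Repeat until all diameters are less than $\rho$.
\end{proof}

Let $h\in(0,10^{-2})$ be a parameter, and put $\sigma=h/100$ and $K=200\max\{K_\sigma,K_*\}$. We call $(x,r)$ an \emph{interior pair} if $x\in\Gamma$ and $u$ is tame in $B_{Kr}(x)$. In that case the tameness hypotheses of Corollary \ref{Rough} hold at all centers in $B_{100r}(x)$ and all radii up to $100r$. Also $(p,8hr)$ is an interior pair for each $p\in\Gamma\cap B_r(x)$.

\begin{lemma}\label{Improve}
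Let $h$ be small depending on $\Lambda$, and let $\eps$ be small depending on $h$ and $\Lambda$. Every interior pair satisfies
$$\beta(x,r)\leq Ch\sup_{p\in\Gamma\cap B_r(x)}\beta(p,8hr)+C_h\eps,$$
where $C$ does not depend on $h$.
\end{lemma}

\begin{proof}
Normalize so that the pair is $(0,1)$, $\sm(0,1)=1$, and the line in Corollary \ref{Rough}(a) is the $x_3$-axis. Write $x=(x',x_3)$ and $d=\dist(\cdot,\Gamma)$. Then $s\leq C$ on $B_{100}$, and $|x'|\leq d(x)+\sigma$ on $B_5$. Because the circles in that corollary are odd, each plane $\{x_3=t\}$ with $|t|\leq5$ contains a point of $\Gamma$ with $|x'|\leq\sigma$.

\textbf{Step 1: Weighted bounds.}
Let $\rho\leq4$. By Corollary \ref{Rough}(a) and Lemma \ref{Cover}, the set $B_5\cap\{\rho\leq d\leq2\rho\}$ is covered by $C\rho^{-3/2}$ balls of radius $\rho/2$ centered in it. Its volume is therefore at most $C\rho^{3/2}$. By Corollary \ref{Rough}(b), the integral of $X$ over it is at most $C\rho^{-1/2}$. Using the Cauchy--Schwarz inequality and summing over dyadic $\rho$, we get
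\begin{equation}\label{Weighted}
\int_{B_5}\big(d\,X+s^2|\nabla n|\big)\leq C.
\end{equation}

Choose a cutoff $\chi(x')$ that equals $1$ for $|x'|\leq\frac12$ and is supported in $|x'|<1$. Let $\zeta$ be an even mollifier supported in $(-h,h)$, with $0\leq\zeta\leq C/h$. For $|t|\leq1$, put $g_t(x)=\chi(x')\zeta(x_3-t)$. Then
\begin{equation}\label{Slab}
\int g_tX\leq C/\eps+C_h.
\end{equation}
This follows from tameness in $B_{2h}(te_3)$ on the region $|x'|\leq h$, and from \eqref{Weighted} on the rest, where $d\geq h/2$.

\textbf{Step 2: Force and torque.}
Define
$$F(t)=\int g_t\,Te_3,\qquad N(t)=\int g_t\;x\times Te_3.$$
Let $f(x_3)$ be smooth and supported in $(-2,2)$, with $|f|\leq1$ and $|f'|\leq C/h$. Test the first formula in \eqref{Balance} with $\chi f\,\xi_0$, where $\xi_0=a+a'\times x$ and $|a|,|a'|\leq1$. The matrix $\nabla\xi_0$ is skew, so its contribution is bounded by the second formula in \eqref{Balance} and by \eqref{Weighted}. The term containing $\nabla\chi$ is supported where $d\geq\frac14$, so it is also bounded by \eqref{Weighted}. Hence
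$$\Big|\int\chi f'\,\xi_0\cdot Te_3\Big|\leq C_h.$$
We may take $f'=\zeta(x_3)-\zeta(x_3-t)$ or $f'=(x_3-t)\zeta(x_3-t)$, since both functions have integral zero. Thus
\begin{equation}\label{Force}
|F(t)-F(0)|+|N(t)-N(0)|+\Big|\int(x_3-t)g_t\,Te_3\Big|\leq C_h.
\end{equation}

\textbf{Step 3: The force is large.}
Let $f'=\zeta(x_3)-\zeta(x_3-1)$, and test \eqref{Balance} with $\chi f\,x$. On the support of $g_t$ we have $|x-te_3|\leq d+2h$. By \eqref{Trace}, \eqref{Weighted} and \eqref{Slab},
$$\int\chi fX\leq\int(g_1-g_0)\,x\cdot Te_3+C_h\leq|F(1)|+Ch/\eps+C_h.$$
The set $\{\chi f=1\}$ contains a ball of radius $\frac14$ centered at a point of $\Gamma$ with $x_3=\frac12$. So the left-hand side is at least $c/\eps$. Taking $h$ and then $\eps$ small, and using \eqref{Force}, we obtain
\begin{equation}\label{Tension}
|F(0)|\geq c/\eps.
\end{equation}

\textbf{Step 4: The defect follows the force.}
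Let $b$ be the supremum in the statement. By Corollary \ref{Rough}(a), $b\leq\sigma$. Fix $p\in\Gamma\cap B_1$, put $t=p_3$, and let $L_p$ realize $\beta(p,8h)$. There is a point of $\Gamma$ within $2\sigma$ of $p+4he_3$. Hence $L_p=p+\R v$ with $v_3=1$ and $|v|\leq2$. On the support of $g_t$,
$$|x-p-(x_3-t)v|\leq C\dist(x,L_p)\leq C\big(d(x)+bh\big).$$
To check the last inequality, suppose first that $|x'|\leq h$. Then $|x-p|\leq3h$, so the point of $\Gamma$ nearest to $x$ lies in $B_{8h}(p)$. If $|x'|>h$, then $|x-p|\leq3|x'|\leq6d(x)$.

Combining this bound with \eqref{Weighted}, \eqref{Slab} and \eqref{Force} gives
$$|N(t)-p\times F(t)|=\Big|\int g_t\,(x-p)\times Te_3\Big|\leq Cbh/\eps+C_h.$$
For $p=0$ this bounds $|N(0)|$. Using \eqref{Force} once more, we find $|p\times F(0)|\leq Cbh/\eps+C_h$. By \eqref{Tension}, every $p\in\Gamma\cap B_1$ lies within $Cbh+C_h\eps$ of the line $\R F(0)$.
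\end{proof}

\section{Proof of the Main Result}

\begin{proof}[Proof of Theorem \ref{Local}]
Fix $h=h(\Lambda)$ so that $Ch\leq\frac12$ in Lemma \ref{Improve}. All smallness conditions on $\eps$ now depend only on $\Lambda$, and they determine $\kappa_0$.

We saw at the end of Section \ref{S4} that $n$ is orientable near each point of $\Omega\setminus\Gamma$. By Lemma \ref{Tame} and Corollary \ref{Rough}(a), every neighborhood of a point of $\Gamma$ contains an odd circle. By \eqref{Residual}, a small translate of this circle lies in $\{s>0\}$. Hence $\Gamma=\Z_1$.

Let $\beta^*\leq1$ be the supremum of $\beta$ over all interior pairs. Lemma \ref{Improve} gives $\beta^*\leq\frac12\beta^*+C\eps$, so $\beta^*\leq C\eps$. By Lemma \ref{Tame}, we can choose $r_0(\Lambda,\kappa)$ so that $(y,t)$ is an interior pair whenever $r\leq r_0R(x)$, $y\in\Gamma\cap B_r(x)$ and $t\leq4r$. Lemma \ref{Cover}, with $b=C\eps$, now gives the covering bound.

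Let $L$ realize $\beta(x,2r)$. It satisfies the first inclusion in \eqref{Flat}. Let $L_0$ be the line given by Corollary \ref{Rough}(a) at $(x,r)$. Each plane orthogonal to $L_0$ that meets $B_r(x)$ contains a point of $\Gamma\cap B_{2r}(x)$ within $\sigma r$ of $L_0$. These points also lie within $C\eps r$ of $L$, so $L$ makes a small angle with $L_0$. Consequently, each point of $L\cap B_r(x)$ is within $C\eps r$ of a point of $\Gamma$ in the same plane. This is the second inclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We use Reifenberg's topological disk theorem \cite{Reifenberg}, see also \cite{DT}, in the following form. There is an absolute $b_0>0$ with this property. Suppose that a relatively closed subset of $\Omega$ satisfies both inclusions in \eqref{Flat}, with $b_0$ in place of $C/\sqrt\kappa$, at each of its points and for all radii below a locally uniform positive bound. Then each of its points has a relative neighborhood that is the image of an open interval under a bi-H\"older homeomorphism.

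After increasing $\kappa_0$, Theorem \ref{Local} verifies this hypothesis for $\Z_1=\Gamma$, which proves (i). The covering bound proves (ii). Finally, $\Z_0=u^{-1}\{0\}\setminus\Gamma$, so (iii) is \eqref{Residual}.
\end{proof}

\end{document}
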